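\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Deforming foliations into Engel structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Eliashberg--Thurston theorem for Engel structures: a $2$-dimensional foliation of a closed $4$-manifold can be deformed smoothly into Engel structures if and only if its tangent and normal bundles are trivial. The analogous statement holds for contact foliations, and hence for all plane fields of constant growth. For contact foliations the deformation can be chosen linear, while a foliation of a Hopf surface shows that this is impossible for foliations in general.
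\end{abstract}

\maketitle

\section{Introduction}

Engel structures are now known to be abundant. Vogel~\cite{Vo09} constructed one on every parallelizable $4$-manifold, Casals, P\'erez, del Pino and Presas~\cite{CPPP17} realized every formal class, and both loose~\cite{CPP20} and overtwisted~\cite{PV20} Engel structures satisfy $h$-principles. It is natural to ask which of the basic tools of $3$-dimensional contact topology have Engel counterparts. For transverse knots this was taken up by Kegel~\cite{Ke22} and Gompf~\cite{Go22}. Here we consider the theorem of Eliashberg and Thurston~\cite{ET98}, by which every oriented $C^2$-foliation of a closed oriented $3$-manifold, except the foliation of $S^2\times S^1$ by spheres, is a $C^0$-limit of contact structures.

Whether foliations can be perturbed to Engel structures is asked in the problem list~\cite[Section~2.5]{NY25}. Some certainly can. The plane fields
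$$\big\langle\partial_{\theta_1},\ \partial_{\theta_4}+\tau(\cos\theta_1\,\partial_{\theta_2}+\sin\theta_1\,\partial_{\theta_3})\big\rangle$$
on $T^4$ are integrable for $\tau=0$ and Engel for $\tau>0$; the case $\tau=1$ is an example from~\cite[Section~3]{Ke22}. However, the Engel condition has order two, so that a perturbation should be small at least in the $C^2$-topology. The constructions quoted above add a large amount of twisting and give no such control. In fact, a general plane field is not a $C^2$-limit of Engel structures, even if there is no topological obstruction (Example~\ref{ex:generic}).

We say that a plane field $\D_0$ can be \textit{deformed into Engel structures} if it belongs to a family $(\D_\tau)_{\tau\in[0,1]}$, smooth on $M\times[0,1]$, such that $\D_\tau$ is Engel for all $\tau>0$. In particular, $\D_0$ is then a $C^\infty$-limit of Engel structures. Our main result says that for foliations only the obvious obstruction exists.

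\begin{thm}\label{thm:mainFol}
For a $2$-dimensional foliation $\F$ of a closed $4$-manifold $M$ the following are equivalent.
\begin{enumerate}
\item[(a)] The bundles $T\F$ and $TM/T\F$ are trivial.
\item[(b)] $T\F$ is a $C^0$-limit of Engel structures.
\item[(c)] $T\F$ can be deformed into Engel structures.
\end{enumerate}
Moreover, for every framing $(e_1,e_2,e_3,e_4)$ of $M$ with $T\F=\langle e_1,e_2\rangle$ the deformation can be chosen in the formal class of this framing.
\end{thm}

There is no assumption on the leaves or on the holonomy. Since every plane field on a $4$-manifold is homotopic to a foliation~\cite{Th74}, we also recover the existence of Engel structures in every formal class. Every torus transverse to $\F$ becomes a transverse torus in the sense of~\cite{PV20,Ke22} for small $\tau>0$.

Halfway between foliations and Engel structures lie the \textit{contact foliations} $(\G,\xi)$. Here $\G$ is a foliation of codimension one and $\xi\subset T\G$ is a contact structure on each leaf; see~\cite{CPP15} for their existence.

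\begin{thm}\label{thm:mainCont}
Let $(\G,\xi)$ be a contact foliation of a closed $4$-manifold. Then $\xi$ can be deformed into Engel structures if and only if it is a trivial bundle. The deformation can be chosen linear, and in the formal class of any framing with $\xi=\langle e_1,e_2\rangle$ and $T\G=\langle e_1,e_2,e_3\rangle$.
\end{thm}

A plane field $\D$ has \textit{constant growth} if $[\D,\D]$ and $[\D,[\D,\D]]$ have constant rank. On a $4$-manifold it is then a foliation, a contact foliation or an Engel structure, and we obtain the following.

\begin{cor}\label{cor:growth}
A plane field $\D$ of constant growth on a closed $4$-manifold $M$ is a $C^\infty$-limit of Engel structures if and only if $\D$ and $TM/\D$ are trivial bundles.
\end{cor}

In contrast to Theorem~\ref{thm:mainCont}, Theorem~\ref{thm:mainFol} cannot be proven by solving the linearized problem, which is obstructed by a maximum principle (Proposition~\ref{prop:Hopf}). Our proof uses two nonlinear effects instead. The first is that a $C^\infty$-small connection can have large parallel transport along an embedded arc: we let the arc spiral into a disk and out again, which conjugates a tiny translation by a large dilation. The second is a way to rotate the normal bundle of $\F$ many times along the orbits of a vector field, without changing where these orbits leave a flow box.

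Section~\ref{section:back} contains background and reduces Theorem~\ref{thm:mainFol} to the construction of a weaker structure. We set up the local problem in Section~\ref{section:box}, and treat the two effects in Sections~\ref{section:amplify} and~\ref{section:foliations}. The latter ends with the proof of Theorem~\ref{thm:mainFol}. Contact foliations are the subject of Section~\ref{section:contact}, and the last section contains the two negative examples.

\subsection*{Conventions:} Everything is smooth. The manifold $M$ is closed and oriented, and all foliations and plane fields are oriented and cooriented. When a framing is given, we use it to define these orientations. We write $\exp(V)$ for the time-one map of a vector field $V$.

\section{Background}\label{section:back}

\subsection{Engel structures}
A plane field $\D$ with local frame $(Y,X)$ is an \textit{Engel structure} if $\E=\D+\langle[Y,X]\rangle$ has rank $3$ and at each point one of $[X,[Y,X]]$ and $[Y,[Y,X]]$ is transverse to $\E$. The \textit{characteristic line field} $\W\subset\D$ is defined by $[\W,\E]\subset\E$. If $(W,X)$ is a frame of $\D$ with $W\in\W$, then $(W,X,[W,X],[X,[W,X]])$ is a framing of $M$. Its homotopy class is the \textit{formal class} of $\D$; see~\cite[Section~2.1]{PV20}. In particular, $\D$ and $TM/\D$ are trivial. This property passes to $C^0$-limits, which proves the necessity statements in the introduction.

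If $[X,[Y,X]]$ is everywhere transverse to $\E$, then $\W$ is spanned by a vector field $Y+cX$. In that case $(Y,X,[Y,X],[X,[Y,X]])$ represents the formal class.

\subsection{Flow boxes}
Let $X$ be a nowhere vanishing vector field on $M$. A \textit{flow chart} is a chart with coordinates $(s,p)\in\R\times\R^3$ in which $X$ is a positive multiple of $\partial_s$. The next lemma is a standard step in the construction of plugs~\cite{Wi66}.

\begin{lem}\label{lem:boxes}
Given a cover of $M$ by flow charts, there are finitely many disjoint boxes $I_i\times\Sigma_i$, each the product of a closed interval and a closed cube in one of the charts, with the following property. Every orbit of $X$ meets some $I_i\times\Sigma_i^0$, where $\Sigma_i^0\subset\Sigma_i$ is the concentric open cube of half the size.
\end{lem}

\begin{proof}
Cover $M$ by finitely many compact products $I\times K$ in the charts, where $I$ is a non-degenerate interval, and treat them one after the other. Suppose that finitely many disjoint transverse cubes have been chosen. For $p\in K$ the segment $I\times\{p\}$ meets them in a finite set. Hence they miss $I_p\times\Sigma_p$ for some open interval $I_p\subset I$ and some cube $\Sigma_p$ centered at $p$. Finitely many $\Sigma_p^0$ cover $K$. For these we choose distinct $s_p\in I_p$ and add the cubes $\{s_p\}\times\Sigma_p$ to our collection. At the end we thicken all cubes slightly.
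\end{proof}

\begin{lem}\label{lem:positive}
Let $U\subset M$ be an open set that meets every orbit of $X$. Let $P=X$ or $P=X^2+bX+c$, with functions $b$ and $c$. Then there is a function $u$ with $Pu>0$ on $M\setminus U$. The same holds on $M\times(0,1]$ for a vector field tangent to the slices $M\times\{\tau\}$.
\end{lem}

\begin{proof}
Every half-orbit meets $U$, since otherwise its limit set would contain an orbit missing $U$. Thus each $p\notin U$ lies on an embedded orbit segment with both endpoints in $U$. Take a thin flow box around it in which $X=\partial_s$, and put $u_p=\kappa(s)\chi e^{\lambda s}$. Here $\chi\geq0$ is a bump function of the transverse coordinates that is positive at $p$. The function $\kappa$ vanishes near the two ends and differs from $1$ only on a part of the box contained in $U$. For large $\lambda$ we have $Pu_p\geq0$ outside $U$ and $Pu_p(p)>0$. Let $u$ be a finite, respectively locally finite, sum of such functions.
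\end{proof}

\subsection{Semi-Engel structures}
Eliashberg and Thurston first make a foliation contact on an open set and then spread the contact condition along curves, cf.~\cite{Al95}. We need an analogue of the second step. It rests on the description of Engel structures by convex curves from~\cite{CPPP17}.

\begin{defi}
A \textbf{semi-Engel structure} is a triple $(X,\D,L)$ consisting of a plane field $\D$ and two vector fields $X\in\D$ and $L$ such that, for a positive frame $(Y,X)$ of $\D$,
\begin{enumerate}
\item[(S1)] $[Y,X]\equiv fL$ modulo $\D$ for a function $f\geq0$, and
\item[(S2)] $(Y,X,L,[X,L])$ is a positive framing.
\end{enumerate}
The set $\{f>0\}$ is the \textbf{Engel locus}. The structure is \textbf{transitive} if every orbit of $X$ meets the Engel locus.
\end{defi}

\begin{prop}\label{prop:spread}
Let $(X_\tau,\D_\tau,L_\tau)$, $\tau\in(0,1]$, be a smooth family of transitive semi-Engel structures on $M$, and assume that $\D_\tau$ extends smoothly to $\tau=0$. Then $\D_0$ can be deformed into Engel structures in the formal class of the framings~(S2).
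\end{prop}

\begin{proof}
We work on $M\times(0,1]$ and drop the index $\tau$. Put $N=[X,L]$. For a $1$-form $\alpha$ with $\alpha(X)=0$ we write $\alpha_1=\mathcal L_X\alpha$ and $\alpha_2=\mathcal L_X\alpha_1$. These forms vanish on $X$ as well, and we set
$$\Delta(\alpha)=(\alpha\wedge\alpha_1\wedge\alpha_2)(N,L,Y).$$
Now let $\alpha$ be the form with kernel $\D+\langle L\rangle$ and $\alpha(N)=1$. Then $\alpha_1(Y)=0$, $\alpha_1(L)=-1$ and $\alpha_2(Y)=\alpha_1([Y,X])=-f$. Therefore $\D=\ker\alpha\cap\ker\alpha_1$ and $\Delta(\alpha)=f$.

If $\alpha'$ is $C^\infty$-close to $\alpha$ and $\alpha'(X)=0$, then $\D'=\ker\alpha'\cap\ker\alpha'_1$ is a plane field close to $\D$ that contains $X$. Choose $Y'\in\D'$ and $L'\in\ker\alpha'$ close to $Y$ and $L$. Since $\alpha'([Y',X])=\alpha_1'(Y')=0$, we have $[Y',X]\equiv f'L'$ modulo $\D'$. The computation above shows that $f'$ has the sign of $\Delta(\alpha')$. As $[X,L']$ is transverse to $\ker\alpha'$, the plane field $\D'$ is Engel, and in the required formal class, as soon as $\Delta(\alpha')>0$.

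Choose $\gamma$ with $\gamma(X)=0$ and $\gamma(Y)=-1$. For a function $u$ and $\delta=\delta(\tau)$ we have
$$\Delta(\alpha+\delta u\gamma)=f+\delta Pu+O(\delta^2),\qquad P=X^2+bX+c,$$
for some functions $b$ and $c$. By Lemma~\ref{lem:positive} we can choose $u$ with $Pu>0$ on $\{f=0\}$. Then $\Delta(\alpha+\delta u\gamma)>0$ for all small $\delta>0$, locally uniformly in $\tau$. Finally, let $\delta(\tau)=\sum c_kw_k(\tau)$, where $(w_k)$ is a locally finite partition of unity on $(0,1]$ with compact supports and the constants $c_k>0$ are sufficiently small. We can arrange that the families $\D'$ and $\D$ are $1/k$-close in the $C^k$-norm on $M\times[2^{-k},2^{-k+1}]$ for every $k\geq1$. Then $\D'$ extends smoothly to $\tau=0$ with $\D'_0=\D_0$.
\end{proof}

\section{Filling a box}\label{section:box}

In this section we formulate the local problem. Put
$$Q=[-40,40]^2\subset\C,\qquad\Sigma=[-40,40]\times Q,\qquad B=[0,1]\times\Sigma.$$
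We use coordinates $(s,t,q)$ with $q=x+iy$, and write $p=(t,q)$. The \textbf{core} is $\Sigma^0=(-1,1)^3\subset\Sigma$. The box is oriented by $(\partial_t,\partial_s,\partial_x,\partial_y)$, and $\Hor=\langle\partial_t,\partial_s\rangle$ is the model of our foliation.

We view $B$ as a bundle with fiber $Q$ over the $(s,t)$-rectangle. A \textbf{connection} is a plane field that is transverse to the fibers and equals $\Hor$ near $\partial B$. A function $\theta$ on $B$ defines the vertical vector field $e^{i\theta}=\cos\theta\,\partial_x+\sin\theta\,\partial_y$.

The derivative of parallel transport along a path acts on vertical directions. By continuity along the path, this action lifts to an increasing diffeomorphism of the line of angles, which commutes with translation by $\pi$. Let $X$ be a vector field in a connection $\D$ all of whose orbits run from $\{s=0\}$ to $\{s=1\}$. The \textbf{reduced angle} of $\theta$ is obtained by transporting $\theta$ back along the orbit to $\{s=0\}$. Modulo $\D$, the bracket $[X,e^{i\theta}]$ is the derivative of $e^{i\theta}$ with respect to this transport. Thus \textit{$(X,\D,e^{i\theta})$ satisfies (S2) if and only if the reduced angle has positive derivative along $X$}.

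We will often use the following elementary fact, which we call \textit{monotone interpolation}. Suppose that a function with positive derivative is given on finitely many disjoint closed subintervals or points of an interval, and that its values on each of them are smaller than those on the next. Then it extends to a function with positive derivative. Since this is a convex condition, extensions that are defined locally in some parameter can be patched by a partition of unity.

\begin{defi}
Let $\theta_0,\theta_1\colon\Sigma\to\R$. A \textbf{filling} from $\theta_0$ to $\theta_1$ is a smooth family of semi-Engel structures $(X_\tau,\D_\tau,e^{i\theta^\tau})$ on $B$, defined for all small $\tau>0$, with the following properties.
\begin{enumerate}
\item[(F1)] Each $\D_\tau$ is a connection, and the family extends smoothly to $\D_0=\Hor$.
\item[(F2)] All orbits of $X_\tau$ run from $\{s=0\}$ to $\{s=1\}$. Outside a fixed compact subset of the interior of $B$ we have $\D_\tau=\Hor$ and $X_\tau=\partial_s$.
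\item[(F3)] $\theta^\tau=\theta_0$ on $\{s=0\}$ and $\theta^\tau=\theta_1$ on $\{s=1\}$.
\end{enumerate}
We write $\theta_0\prec\theta_1$ if a filling exists.
\end{defi}

Near $\partial B$ the semi-Engel condition reads $\partial_s\theta>0$. By monotone interpolation, fillings can therefore be stacked in the $s$-direction, and $\prec$ is transitive. For the same reason we can make $\theta^\tau$ agree near $\partial B$ with any given function that has the boundary values (F3) and satisfies $\partial_s\theta>0$ near $\partial B$.

To create curvature we use the basic loop of convex integration~\cite{Gr86}. Let $I=[2/5,3/5]$, and fix a function $\psi\geq0$ supported in the interior of $I$ with
$$\int\psi\,ds=1,\qquad\int\psi\,e^{15\pi is}\,ds=\int\psi\,e^{30\pi is}\,ds=0.$$
For example, convolve the normalized indicator function of an interval of length $2/15$ with a narrow bump function. Given $\vartheta_*\colon\Sigma\to\R$, we put
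\begin{equation}\label{eq:angle}
\vartheta(s,p)=\vartheta_*(p)+15\pi(s-2/5),
\end{equation}
which increases by $3\pi$ along $I$. For functions $v\colon\Sigma\to\C$ and $c\geq2|v|$ we then have
\begin{equation}\label{eq:loop}
f:=\psi\cdot\big(c+2\operatorname{Re}(\bar ve^{i\vartheta})\big)\geq0\qquad\text{and}\qquad\int_0^1fe^{i\vartheta}\,ds=v.
\end{equation}

\begin{lem}\label{lem:bump}
Let $\Sigma'$ be a compact subset of the interior of $\Sigma$. For every $\theta_0$ there is a filling from $\theta_0$ to $\theta_0+5\pi$ with $X_\tau=\partial_s$ such that every orbit in $[0,1]\times\Sigma'$ meets the Engel locus.
\end{lem}

\begin{proof}
Use~\eqref{eq:loop} with $\vartheta_*=\theta_0+\pi$, $v=0$ and $c=\tau c_0$, where $c_0\geq0$ is supported in the interior of $\Sigma$ and positive on $\Sigma'$. Let $\D_\tau$ be spanned by $X=\partial_s$ and $Y=\partial_t-\int_0^sfe^{i\vartheta}\,ds$. Then $[Y,X]=fe^{i\vartheta}$. Define the angle function to be $\vartheta$ on $I\times\Sigma$ and extend it by monotone interpolation.
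\end{proof}

A vector field $V$ on $Q$ induces a vector field $\widehat V$ on the space $Q\times\R$ of points and angles. It depends linearly on the $1$-jet of $V$ and is $\pi$-periodic in the angle.

\begin{defi}
A \textbf{move} is a diffeomorphism $\Phi$ of $\Sigma$ together with a lift $\widehat\Phi$ to $\Sigma\times\R$, of one of the following two types.
\begin{itemize}
\item A \textbf{horizontal move} is $\Phi=\exp(c\,\partial_t)$, for a function $c$ supported in the interior of $\Sigma$. Its lift is $\Phi\times\mathrm{id}$.
\item A \textbf{vertical move} is $\Phi(t,q)=\big(t,\exp(\beta(t)V)(q)\big)$, where $\beta$ takes values in $[0,1]$ and is supported in $(-40,40)$, and $V$ is supported in the interior of $Q$. Its lift is given by $\exp(\beta(t)\widehat V)$.
\end{itemize}
For $\theta\colon\Sigma\to\R$ we denote by $\Phi_*\theta$ the function whose graph is the image of the graph of $\theta$ under $\widehat\Phi$.
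\end{defi}

Note that $\Phi_*(\theta+\pi)=\Phi_*\theta+\pi$ and that the inverse of a move is a move. The point of the next statement is that the constant does not depend on the move.

\begin{prop}\label{prop:move}
If $\Phi$ is a move and $\theta_1>\Phi_*\theta_0+12\pi$, then $\theta_0\prec\theta_1$.
\end{prop}

For a horizontal move this is immediate. Take $\D_\tau=\Hor$ and $X=\partial_s+\eta'(s)c\,\partial_t$, where $\eta$ equals $0$ near $s=0$ and $1$ near $s=1$, and apply monotone interpolation along the orbits. Vertical moves are treated in the next section.

\section{Amplifying holonomy}\label{section:amplify}

A vertical move can be very far from the identity, but we have to realize it by connections that converge to $\Hor$. We exploit that a translation is conjugate to arbitrarily small translations. Similar ideas appear in the study of distortion and renormalization in diffeomorphism groups~\cite{CF06,BGH}.

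\begin{defi}
An \textbf{elementary pair} in an open square $P\subset Q$ is a pair $(A,S)$ of vector fields with compact support in $P$, both pointwise multiples of $\partial_x$ or both pointwise multiples of $\partial_y$, such that
\begin{equation}\label{eq:affine}
\exp(rS)\circ\exp(bA)\circ\exp(-rS)=\exp(e^rbA)\qquad\text{for all }r,b\in\R.
\end{equation}
We call $\partial_x$, respectively $\partial_y$, the \textbf{direction} of the pair.
\end{defi}

\begin{ex}\label{ex:pair}
Let $u\colon(-1,1)\to\R$ be an odd increasing diffeomorphism with $u(x)=\exp(\exp(1/(1-x)))$ near $x=1$. The functions $1/u'$ and $u/u'$ are flat at $\pm1$. Hence $\partial_u$ and $u\partial_u$ extend by zero to smooth vector fields on the $x$-axis. Let $\lambda,\mu\geq0$ be bump functions with $\mu=1$ on $\supp\lambda\neq\emptyset$. Then $A=\lambda(y)\partial_u$ and $S=\mu(y)u\partial_u$ satisfy~\eqref{eq:affine}. We get further pairs by translating and rescaling the plane, by exchanging $x$ and $y$, and by multiplying $A$ with a constant.
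\end{ex}

\begin{lem}\label{lem:Trotter}
Let $V$ be supported in the interior of $Q$ and let $r>0$. There are elementary pairs $(A_j,S_j)$, $j=1,\dots,m$, in squares $P_j$ of side less than $r$, and functions $\lambda_j\colon[0,1]\to[0,1]$ going from $0$ to $1$ with $\supp\lambda_j'\subset(\frac{j-1}m,\frac jm)$, such that
$$\exp\big(\lambda_1(\sigma)\widehat A_1\big)\circ\dots\circ\exp\big(\lambda_m(\sigma)\widehat A_m\big)$$
is as $C^0$-close to $\exp(\sigma\widehat V)$ as we wish, uniformly in $\sigma\in[0,1]$.
\end{lem}

\begin{proof}
The coefficient of $A$ in Example~\ref{ex:pair} has positive integral, so its rescalings can be used as mollifiers. Mollify the two components of $V$ and replace the convolutions by Riemann sums. This approximates $V$ in the $C^1$-norm by a finite sum $A_1'+\dots+A_l'$ of first members of elementary pairs in small squares. The flows of the lifted vector fields are then $C^0$-close. Now let $A_1,\dots,A_m$ be the list $A_1'/N,\dots,A_l'/N$, repeated $N$ times. For large $N$ the claim follows from the Lie--Trotter product formula.
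\end{proof}

\subsection{Cells}
Fix an elementary pair $(A,S)$ in $P$, a function $\vartheta_*$ on $\Sigma$, and functions $a,b\colon(-40,40)\to[0,1]$ with compact supports. We assume that $\supp a$ lies to the left of $\supp b$. Let $J\subset(-40,40)$ be a compact neighborhood of $\supp a'\cup\supp b'$, and assume that $a(t_-)=1$ for some $t_-\notin J$. From these data we construct a \textbf{cell}. It consists of a connection $\D$ and a vector field $X\in\D$ on $B$, depending smoothly on parameters $\eps,\delta\in[0,1]$ and $n\in\R$.

Put
$$k_t=\exp(\eps a(t)S)\circ\exp(\delta b(t)A)\qquad\text{and}\qquad v=\eps a'(t)S+\delta b'(t)A.$$
Since $a$ and $b$ have disjoint supports, $v$ generates the isotopy $k_t$. Choose a function $c_0\geq2|a'S|+2|b'A|$ with compact support in the interior of $J\times P$. Define $f$ by~\eqref{eq:angle} and~\eqref{eq:loop} with $c=(\eps+\delta)c_0$.

On $\{s\leq1/4\}$ let $\D$ be the image of $\Hor$ under
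$$(s,t,q)\longmapsto\big(s,t,\exp(\eta(s)\eps a(t)S)\circ\exp(\eta(s)\delta b(t)A)(q)\big),$$
where $\eta=0$ near $s=0$ and $\eta=1$ near $s=1/4$. On $\{s\geq1/4\}$ let
$$\D=\Big\langle\partial_t+v-\int_0^sfe^{i\vartheta}\,ds,\ \partial_s\Big\rangle.$$
The two definitions match, and $\D=\Hor$ for $s\geq3/5$ by~\eqref{eq:loop}. Parallel transport along the line $\ell_t=[0,1]\times\{t\}$ is $k_t$. The curvature of $\D$ is $fe^{i\vartheta}$. It is supported in a fixed compact subset of the interior of $I\times J\times P$. Note that $\D$ does not depend on $n$, and that $\D=\Hor$ for $\eps=\delta=0$.

Choose $t_+<40$ to the right of $J$ and of $\supp b$. Let $\mathcal A$ be a thin annulus, bounded by two convex curves, that closely follows the boundary of the rectangle $[3/10,7/10]\times[t_-,t_+]$. It is disjoint from $I\times J$. Let $\Psi_n$, $n\in\R$, be a flow on the base that is the identity outside the outer boundary of $\mathcal A$ and, in suitable coordinates, rotates the inner disk by the angle $2\pi n$. For $n\in\Z$ the map $\Psi_n$ is the $n$-th power of a Dehn twist in $\mathcal A$. We let $X$ be the horizontal lift of $(\Psi_n)_*\partial_s$.

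\begin{lem}\label{lem:cell}
Assume that $n\in\Z$ or $\eps=\delta=0$. For a suitable direction of the rotation $\Psi_n$ the following holds.
\begin{enumerate}
\item[(i)] The orbit of $X$ starting at $(0,t,q)$ ends at $(1,t,g_t(q))$, and the transport along it is
$$g_t=\exp(\eps a(t)S)\circ\exp\big(e^{n\eps}\delta b(t)A\big).$$
\item[(ii)] Transport along any part of an orbit is supported in $P$ and preserves the direction of the pair. In particular, it changes each angle by less than $\pi$.
\item[(iii)] If $n\in\Z$, then $X=\partial_s$ on $I\times J\times Q$. The orbit starting at $(0,t,q)$ meets $I\times J\times P$ if and only if $(t,q)\in J\times P$, and then in a single segment $I\times\{(t,q')\}$.
\end{enumerate}
\end{lem}

\begin{proof}
The orbit projects to $\Psi_n(\ell_t)$. For $\eps=\delta=0$, statements (i) and (ii) are trivial, so let $n\in\Z$. Then $\Psi_n$ is the identity near $I\times J$, and thus $X=\partial_s$ over this set. Over its complement, the vertical components of all horizontal lifts are multiples of the direction of the pair and are supported in $P$. This gives (ii) and (iii). For the last claim in (ii), observe that the transport fixes all angles representing this direction or its opposite, and that these are spaced by $\pi$.

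For (i) we use that $\D$ is flat over the complement of $I\times J$. If $\ell_t$ misses the inner disk, then $b(t)=0$, and $\Psi_n(\ell_t)$ differs from $\ell_t$ by a homotopy inside $\mathcal A$. So the transport is $k_t=g_t$.

Otherwise, for $i=0,1$, let $\gamma_i$ be the loop that starts at $(i,t)$, follows $\ell_t$ to $\mathcal A$, runs once around $\mathcal A$ and returns. We orient both loops in the same way around $\mathcal A$. Up to homotopy in the flat region, $\Psi_n(\ell_t)$ traverses $\gamma_0^{-n}$, then $\ell_t$, and then $\gamma_1^{n}$. In the flat region each $\gamma_i$ is homotopic to the boundary of $[0,1]\times[t_-,40]$. Transport is trivial along three sides of this rectangle, and equals $k_{t_-}=\exp(\eps S)$ along the fourth. For the right choice of direction, the transport along $\Psi_n(\ell_t)$ is therefore
$$\exp(n\eps S)\circ k_t\circ\exp(-n\eps S),$$
which equals $g_t$ by~\eqref{eq:affine}.
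\end{proof}

With $\eps=1/N$, $\delta=e^{-N}$ and $n=N^2$ we have $e^{n\eps}\delta=1$, while $\D$ converges to $\Hor$ as $N\to\infty$. Since $n$ has to be an integer, a continuous family requires two cells that take turns.

\begin{lem}\label{lem:parameters}
There are smooth functions $\eps_i,\delta_i\colon[0,1]\to[0,1]$ vanishing at $0$, and $n_i\colon(0,1]\to\R$, for $i=0,1$, with the following properties. Near every $\tau>0$ in $\supp\eps_i\cup\supp\delta_i$ the function $n_i$ is a constant integer, and
$$e^{n_0\eps_0}\delta_0+e^{n_1\eps_1}\delta_1=1\qquad\text{on }(0,1].$$
\end{lem}

\begin{proof}
Let $(w_k)_{k\geq0}$ be a partition of unity on $(0,1]$ with $\supp w_k\subset(2^{-k-1},2^{-k+1})$. Let $\chi_k$ be a cut-off function supported in the same interval and equal to $1$ on $\supp w_k$. For positive integers $N_k$ put
$$\eps_i=\sum_{k\equiv i\ (2)}\chi_k/N_k,\qquad\delta_i=\sum_{k\equiv i\ (2)}e^{-N_k}w_k,$$
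and let $n_i=N_k^2$ near $\supp\chi_k$ for $k\equiv i$ modulo $2$. If $N_k$ grows fast enough, then $\eps_i$ and $\delta_i$ extend smoothly by zero to $\tau=0$.
\end{proof}

\subsection{Realizing a vertical move}

\begin{proof}[Proof of Proposition~\ref{prop:move}]
Let $\Phi$ be the vertical move given by $\beta$ and $V$. Choose $r$ so small that, for every $t$, the function $\theta_0(t,\cdot)$ varies by less than $\pi$ on squares of side $r$. Apply Lemma~\ref{lem:Trotter} and put $b_j=\lambda_j\circ\beta$. The hypothesis is open under $C^0$-small changes of $\widehat\Phi$. We may thus assume that it also holds for
$$\Phi'(t,q)=\big(t,\exp(b_1(t)A_1)\circ\dots\circ\exp(b_m(t)A_m)(q)\big)$$
with its obvious lift.

Choose bump functions $a_1,\dots,a_m$ with disjoint supports to the left of $\supp\beta$, each equal to $1$ on some interval. Let $J_j$ be the union of a small compact neighborhood of $\supp a_j'$ and the preimage under $\beta$ of a small compact neighborhood of $\supp\lambda_j'$. These sets are pairwise disjoint, and
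\begin{equation}\label{eq:order}
\text{on }J_j\text{ we have }a_l=b_l=0\text{ for all }l>j.
\end{equation}
Pick $q_j\in P_j$ and set $\theta^j(t)=\theta_0(t,q_j)+2\pi$. Then
\begin{equation}\label{eq:osc}
\theta_0+\pi<\theta^j<\theta_0+3\pi\qquad\text{on }J_j\times P_j.
\end{equation}

We divide $B$ in the $s$-direction into $2m$ boxes, labeled from $s=0$ to $s=1$ by
$$(m,0),\ (m,1),\ (m-1,0),\ \dots,\ (1,0),\ (1,1).$$
After rescaling $s$, we put into the box $(j,i)$ the cell with data $(A_j,S_j)$, $a_j$, $b_j$, $J_j$ and $\vartheta_*=\theta^j+5\pi i$. Its parameters are $\eps_i(\tau)$, $\delta_i(\tau)$ and $n_i(\tau)$ from Lemma~\ref{lem:parameters}. This defines $(X_\tau,\D_\tau)$ satisfying (F1) and (F2).

By Lemma~\ref{lem:cell}(i), transport through the two cells with index $j$ is
$$\exp\big((\eps_0+\eps_1)a_j(t)S_j\big)\circ\exp(b_j(t)A_j).$$
Its action on angles is the one given by $\widehat S_j$ and $\widehat A_j$, because both lifts fix the angle of the direction of the pair. So the total transport, including angles, converges uniformly to $\widehat\Phi'$ as $\tau\to0$. For small $\tau$, the reduced angle of $\theta_1$ at the end of the orbit starting at $(0,p)$ is therefore larger than $\theta_0(p)+12\pi$.

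It remains to define the angle function. For (S1) it suffices that it agrees with the function $\vartheta$ of each cell wherever that cell has non-zero curvature. Consider the orbit starting at $(0,p)$, where $p=(t,q)$. It can meet curvature in the cells with index $j$ only if $t\in J_j$, and this happens for at most one $j$. By~\eqref{eq:order}, the transport through all preceding cells is then trivial. So the orbit meets curvature only if $p\in J_j\times P_j$, and only on the two segments described in Lemma~\ref{lem:cell}(iii). Along these segments the reduced angle of $\vartheta$ has positive derivative. By Lemma~\ref{lem:cell}(ii), applied to both cells at once, it takes values in
$$(\theta^j-\pi,\ \theta^j+4\pi)\quad\text{for }i=0,\qquad(\theta^j+4\pi,\ \theta^j+9\pi)\quad\text{for }i=1.$$
By~\eqref{eq:osc}, both intervals lie between $\theta_0(p)$ and $\theta_0(p)+12\pi$. Hence monotone interpolation yields a reduced angle with positive derivative that has the prescribed values on these segments and at both ends.

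This can be done smoothly near each $(p,\tau)$. Indeed, the curvature is supported in the interiors of the sets $I\times J_j\times P_j$, and near each $\tau>0$ a cell either has constant integral $n_i$ or is flat. Patching by a partition of unity in $(p,\tau)$ completes the filling.
\end{proof}

\section{Deforming foliations}\label{section:foliations}

We now compose moves in such a way that the points of $\Sigma$ return to their original position while the angles over the core drop by an arbitrary amount. As in Wilson's plug~\cite{Wi66}, a twist is undone by a symmetric copy of itself. Here the symmetry turns the twist upside down, so that the two contributions to the angle do not cancel.

\begin{lem}\label{lem:twist}
There are constants $m$ and $C'$ such that for every $k\geq0$ there are moves $\Phi_1,\dots,\Phi_m$ with $\Phi_m\circ\dots\circ\Phi_1=\mathrm{id}$ and the following property. The lift $\widehat\Phi_m\circ\dots\circ\widehat\Phi_1$ adds at most $C'$ to each angle, and at most $C'-2\pi k$ to each angle over the core.
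\end{lem}

\begin{proof}
Let $\beta$ be an even cut-off function supported in $[-3,3]$ and equal to $1$ on $[-2,2]$. Consider the vertical move
$$T(t,q)=\big(t,e^{-2\pi ik\beta(t)\beta(|q|)}q\big).$$
It is supported in $N=\{|t|\leq3,\ |q|\leq3\}$. The flow defining $T$ preserves the circles $|q|=\mathrm{const}$. Thus it changes the angle of a vector relative to these circles by less than $\pi$, and at $q=0$ it is a rotation. Consequently $\widehat T$ adds less than $\pi-2\pi k\beta(t)\beta(|q|)$ to each angle. This is at most $\pi$ everywhere and equals $\pi-2\pi k$ over the core.

On $[-10,10]^3$ the shear $\rho_h(t,x,y)=(t+y,x,y)$ agrees with a horizontal move. On the same cube, $\rho_v(t,x,y)=(t,x,y-2t)$ agrees with a product of two vertical moves. To see this, cut off the vector field $\partial_y$ and the function $-2t$, and write the latter as a difference of two non-negative functions. The composition $\rho_h\rho_v\rho_h\rho_v$ acts by
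$$(t,y)\mapsto(t,y-2t)\mapsto(y-t,y-2t)\mapsto(y-t,-y)\mapsto(-t,-y),$$
and points of $N$ stay in the cube throughout. So there is a product $\rho$ of moves, independent of $k$, with $\rho(t,q)=(-t,\bar q)$ on $N$.

Since $\rho(N)=N$ and $\beta$ is even, we have $\rho^{-1}\circ T\circ\rho=T^{-1}$ on all of $\Sigma$. The required sequence of moves is $\rho^{-1}\circ T\circ\rho\circ T$. The lifts of $\rho$ and $\rho^{-1}$ change angles by an amount that is bounded independently of $k$, and the estimates follow.
\end{proof}

\begin{prop}\label{prop:box}
There is a constant $C$ with the following property. If $\theta_1>\theta_0+C$ on $\Sigma\setminus\Sigma^0$, then $\theta_0\prec\theta_1$. Moreover, we can choose the filling and a compact set $\Sigma'\supset\Sigma^0$ such that $X_\tau=\partial_s$ outside $[0,1]\times\Sigma'$ and every orbit in $[0,1]\times\Sigma'$ meets the Engel locus.
\end{prop}

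\begin{proof}
Let $C=C'+(13m+5)\pi$. For the moves from Lemma~\ref{lem:twist} define
$$\theta^{(0)}=\theta_0+5\pi,\qquad\theta^{(l)}=(\Phi_l)_*\theta^{(l-1)}+13\pi\quad(l=1,\dots,m).$$
The lifts commute with translation by $\pi$. Hence $\theta^{(m)}\leq\theta_0+C$ on $\Sigma$ and $\theta^{(m)}\leq\theta_0+C-2\pi k$ on $\Sigma^0$. For large $k$ it follows that $\theta^{(m)}<\theta_1$ everywhere. Now Proposition~\ref{prop:move} gives
$$\theta^{(0)}\prec\theta^{(1)}\prec\dots\prec\theta^{(m-1)}\prec\theta_1.$$
Choose a compact set $\Sigma'\supset\Sigma^0$ in the interior of $\Sigma$ such that the resulting filling has $X_\tau=\partial_s$ outside $[0,1]\times\Sigma'$. In front of it we stack the filling from Lemma~\ref{lem:bump}.
\end{proof}

Nothing is assumed about $\theta_1-\theta_0$ on the core, and this is what makes the global argument short.

\begin{proof}[Proof of Theorem~\ref{thm:mainFol}]
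Clearly (c) implies (b), and we saw in Section~\ref{section:back} that (b) implies (a). Assume (a), fix a framing with $T\F=\langle e_1,e_2\rangle$, and put $X=e_2$.

We apply Lemma~\ref{lem:boxes} to flow charts $(s,t,q)$ with our orientation conventions in which the leaves are given by $q=\mathrm{const}$. After reparametrizing each coordinate, we obtain disjoint copies of $B$ in $M$ on which $T\F=\Hor$, such that the union $U$ of the sets $(0,1)\times\Sigma^0$ meets every orbit of $X$. After a homotopy of the framing, which only rescales $X$, we may assume that $(e_2,e_3,e_4)=(\partial_s,\partial_x,\partial_y)$ on these boxes.

For $\theta\colon M\to\R$ put $L_\theta=\cos\theta\,e_3+\sin\theta\,e_4$. Modulo $T\F+\langle L_\theta\rangle$ we have
$$[X,L_\theta]\equiv(X\theta+h)\,L_{\theta+\pi/2},$$
where $|h|$ is bounded by a constant $C_1$ independent of $\theta$. Multiplying the function from Lemma~\ref{lem:positive} by a large number, we find $\theta$ with $X\theta>\max(C,C_1)$ on $M\setminus U$. Then $(X,T\F,L_\theta)$ is semi-Engel near $M\setminus U$. In each box, the restrictions of $\theta$ to $\{s=0\}$ and $\{s=1\}$ satisfy the hypothesis of Proposition~\ref{prop:box}. We insert the resulting fillings, arranged to agree with $\theta$ near $\partial B$.

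This gives a family of semi-Engel structures $(X_\tau,\D_\tau,L_\tau)$ on $M$, defined for small $\tau>0$, and $\D_\tau$ extends smoothly to $\D_0=T\F$. These structures are transitive. Indeed, an orbit of $X_\tau$ that misses all the sets $[0,1]\times\Sigma'$ would be an orbit of $X$ missing $U$. By Proposition~\ref{prop:spread}, $T\F$ can be deformed into Engel structures.

To determine the formal class, we identify $\D_\tau$ with $T\F$ and $TM/\D_\tau$ with $TM/T\F$ by projection. The class is then determined by the nowhere vanishing sections $X_\tau$ and $L_\tau$ of these two plane bundles. They differ from $e_2$ and $L_\theta$ only inside disjoint $4$-balls. Since $\pi_4(S^1)=0$, they are homotopic to $e_2$ and $L_\theta$, and $L_\theta$ is homotopic to $e_3$.
\end{proof}

\section{Deforming contact foliations}\label{section:contact}

Let $(\G,\xi)$ be a contact foliation with a framing as in Theorem~\ref{thm:mainCont}. Such a framing exists whenever $\xi$ is trivial. Replacing $(e_3,e_4)$ by $(-e_3,-e_4)$ does not change the formal class, so we may assume $e_3=[e_1,e_2]$. Put $X=e_2$, and let $\alpha$ be the leafwise $1$-form with kernel $\xi$ and $\alpha(e_3)=1$.

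We consider leafwise $1$-forms $\omega$ with values in the line bundle $TM/T\G$, which we trivialize by $e_4$. Let $d_\G$ be the leafwise differential defined by the Bott connection. We call $\omega$ \textbf{admissible} with \textbf{density} $F$ if
$$i_Xd_\G\omega=F\alpha.$$
This just says that $d_\G\omega$ vanishes on $\xi$, so $d_\G\omega$ is the Rumin differential~\cite{Ru94} of $\omega|_\xi$. For $v\in T\G$ write $v^\tau=v+\tau\omega(v)e_4$. We call $\D_\tau=\{v^\tau:v\in\xi\}$ a \textbf{linear deformation} of $\xi$.

\begin{lem}\label{lem:linear}
If $\omega$ is admissible with positive density, then $\D_\tau$ is Engel for all small $\tau>0$, and it lies in the formal class of the given framing.
\end{lem}

\begin{proof}
Let $\nu$ be the $1$-form with kernel $T\G$ and $\nu(e_4)=1$, and extend $\omega$ by $\omega(e_4)=0$. For vector fields $v,w$ tangent to $\G$ we compute
$$(\nu-\tau\omega)\big([v^\tau,w^\tau]\big)=\tau\,d_\G\omega(v,w)+O(\tau^2).$$
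For $(v,w)=(e_1,e_2)$ this shows that the hyperplane field $\E_\tau=[\D_\tau,\D_\tau]$ is the kernel of a form $\nu-\tau\omega+O(\tau^2)$. Here all error terms are smooth and divisible by $\tau^2$. Using the formula for $(v,w)=(e_2,e_3)$, we see that this form takes the value $\tau F+O(\tau^2)>0$ on $[e_2^\tau,[e_1^\tau,e_2^\tau]]$.
\end{proof}

In a flow chart $(s,x,y,w)$ with $X=\partial_s$ and leaves $w=\mathrm{const}$, the plane field $\xi$ is the kernel of $\cos\theta\,dy-\sin\theta\,dx$ for a function $\theta$ with $\partial_s\theta\neq0$. In such a chart we use this form in place of $\alpha$, and trivialize $TM/T\G$ by $\partial_w$. This changes densities by a nowhere vanishing factor, whose sign can be corrected by replacing $\omega$ with $-\omega$.

Suppose that $F(s,x,y,w)$ and $h(x,y,w)$ have compact support and satisfy
\begin{equation}\label{eq:exact}
\int F\alpha\,ds=d_\G h.
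\end{equation}
Let $\eta(s)$ go from $0$ to $1$ within the chart. Then $\int_{-\infty}^sF\alpha\,ds-d_\G(\eta h)$ is a compactly supported admissible form with density $F$.

\begin{lem}\label{lem:propagate}
Suppose that some admissible form has density $F_0\geq0$, and that every orbit of $X$ meets $U=\{F_0>0\}$. Then there is an admissible form with positive density.
\end{lem}

\begin{proof}
For $p\notin U$ take a thin flow chart around an embedded orbit segment that contains $p$ and enters $U$. Since $\alpha$ rotates, there are two bump functions $\psi_1(s),\psi_2(s)$, supported in a part of the chart contained in $U$, for which the covectors $\int\psi_i\alpha\,ds$ are linearly independent. We start with a non-negative bump function at $p$ and add multiples of $\psi_1$ and $\psi_2$, with coefficients depending on $(x,y,w)$, to achieve~\eqref{eq:exact} with $h=0$. The resulting density is non-negative outside $U$ and positive at $p$. A finite sum of such densities is positive on $M\setminus U$. Now add a large multiple of $F_0$.
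\end{proof}

To produce $F_0$ we modify $X$, so that $\xi$ turns by more than $\pi$ along the orbits through certain thin walls.

\begin{proof}[Proof of Theorem~\ref{thm:mainCont}]
Locally $\tan\theta$ can be used as a coordinate in place of $s$. So $M$ is covered by flow charts in which $\xi=\ker(dy-s\,dx)$. Apply Lemma~\ref{lem:boxes} to these charts, make a linear change of coordinates in each box, and rescale $X$. We obtain disjoint boxes $[-1,1]\times\Sigma$ with $X=\partial_s$ and $\xi=\ker(dy-s\,dx)$, and open sets $\Sigma^0$ that are relatively compact in the interior of $\Sigma$. The union $U_0$ of the sets $(-\frac12,\frac12)\times\Sigma^0$ meets every orbit. In each box choose an open set $\Sigma^1\supset\overline{\Sigma^0}$ and a cut-off function $\chi$ that is supported in the interior of $\Sigma$ and equals $1$ near $\overline{\Sigma^1}$.

\textit{Changing $X$.} Let $\zeta$ be a $1$-periodic function with $\zeta'\leq\frac12$ everywhere and $\zeta'=-3$ on $[-\frac1{20},\frac1{20}]$. Let $\eta\colon[-1,1]\to[0,1]$ equal $0$ near $s=-1$ and $1$ near $s=1$. For small $r>0$ and $\lambda\in[0,1]$ the formula
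$$\Phi_\lambda(s,x,y,w)=\big(s,\ x+\lambda\eta(s)\chi(x,y,w)\,r\zeta(y/r),\ y,\ w\big)$$
defines a diffeomorphism of the box that preserves the leaves. Near the boundary of the box, $(\Phi_\lambda)_*\xi$ contains $\partial_s$, and its angle increases with $s$. At $s=-1$ this angle is $-\pi/4$. At $s=1$ it is the angle $\theta^+_\lambda\in(0,\pi)$ of the vector
$$\big(1+\lambda\chi\zeta'(y/r)+O(r),\ 1\big).$$
By monotone interpolation we extend the angle to functions $\theta_\lambda$ on the box with $\partial_s\theta_\lambda>0$, depending smoothly on $\lambda$, with $\theta_0=\arctan s$. Then
$$\xi_\lambda=\Phi_\lambda^*\ker(\cos\theta_\lambda\,dy-\sin\theta_\lambda\,dx)$$
is a family of leafwise contact structures that agree with $\xi$ near the boundary, and $\xi_\lambda$ contains $X_\lambda=\Phi_\lambda^*\partial_s$.

By Gray stability~\cite[Theorem~2.2.2]{Ge08}, the family $\xi_\lambda$ is induced by an isotopy that preserves each leaf. The generating vector field is given by a pointwise formula, so it is smooth on $M$ and supported in the boxes. Hence it suffices to find an admissible form with positive density for $(\xi_1,X_1)$.

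The vector field $X_1$ is $O(r)$-close to $X$ in the $C^0$-norm. By compactness and Gronwall's inequality, every orbit of $X_1$ meets $U_0$ if $r$ is small. Moreover, $\Phi_1(\overline{U_0})$ is contained in the union of the sets $(-1,1)\times\Sigma^1$. We now use $\Phi_1$ as a chart, so that $X_1=\partial_s$ and $\alpha=\cos\theta_1\,dy-\sin\theta_1\,dx$. By Lemma~\ref{lem:propagate}, it remains to solve~\eqref{eq:exact} with $F\geq0$ and $F(s_0,p_0)>0$, for any given $s_0\in(-1,1)$ and $p_0=(x_0,y_0,w_0)\in\Sigma^1$. A finite sum of such solutions then serves as $F_0$.

\textit{Constructing $F$.} For $p\in\Sigma$ let $K_p$ be the open convex cone generated by the covectors $\alpha(s,p)$, $s\in(-1,1)$. If a smooth covector field lies in $K_p$ for all $p$ in a compact set, then near that set it can be written as $\int G\alpha\,ds$. Here $G\geq0$ is smooth, compactly supported in $s\in(-1,1)$, and positive at $s=s_0$. To see this, subtract a small multiple of $\int\psi\alpha\,ds$, where $\psi$ is a bump function at $s_0$. Locally the remainder is a positive combination of two independent covectors $\int\psi_i\alpha\,ds$ with $\psi_i\geq0$, and we patch by a partition of unity.

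For small $r$ we have $\theta_1^+>\arctan\frac12$. Thus $K_p$ contains $dy-c\,dx$ whenever $|c|\leq\frac12$. On the \textit{walls}, where $y$ is within $r/20$ of $r\Z$ and $\chi=1$ nearby, we have $\theta_1^+>3\pi/4$. There $\alpha$ turns by more than $\pi$, and $K_p$ is the whole plane.

Choose $y_1\in r\Z$ with $y_0+r\leq y_1<y_0+2r$, and put
$$u=y-y_0+r-(x-x_0)^2,\qquad h=\kappa(u)\,\mu(y)\,\sigma(w).$$
Here $\kappa$ vanishes on $(-\infty,0]$ and has positive derivative on $(0,\infty)$. The function $\mu$ decreases from $1$ to $0$ within $|y-y_1|\leq r/20$, and $\sigma\geq0$ is a narrow bump function at $w_0$. On the support of $h$ we have $|x-x_0|\leq2\sqrt r$ and $|y-y_0|\leq3r$. For small $r$ this support lies in the interior of $\{\chi=1\}$, and on it $du=dy-2(x-x_0)\,dx$ lies in $K_p$.

We can therefore write $du=\int G_1\alpha\,ds$ near $\supp h$, and $-dy=\int G_2\alpha\,ds$ near the part of $\supp h$ with $|y-y_1|\leq r/20$. Then
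$$F=\sigma(w)\big(\kappa'(u)\mu(y)\,G_1-\kappa(u)\mu'(y)\,G_2\big)$$
is non-negative, is positive at $(s_0,p_0)$, and satisfies~\eqref{eq:exact}. Together with Lemma~\ref{lem:linear} this proves the theorem.
\end{proof}

Corollary~\ref{cor:growth} follows from Theorems~\ref{thm:mainFol} and~\ref{thm:mainCont}.

\section{Two negative examples}\label{section:examples}

Let $\D_\tau$ be any deformation of a foliation $\F$ with trivial tangent bundle. Its curvature has the form $\tau\sigma+O(\tau^2)$ for a section $\sigma$ of $TM/T\F$. The first-order term forces the Engel condition if $\sigma$ has no zeros and the leafwise $1$-form $\sigma\wedge\nabla\sigma$ has no zeros, where $\nabla$ is the Bott connection. In analogy with~\cite{ET98} we then call the deformation \textbf{linear}. The family on $T^4$ from the introduction is an example.

\begin{prop}\label{prop:Hopf}
Let $M$ be the quotient of $\C^2\setminus\{0\}$ by $g(z,w)=(2z,2iw)$, and let $\F$ be the foliation given by $w=\mathrm{const}$. Then $T\F$ can be deformed into Engel structures, but it admits no linear deformation.
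\end{prop}

\begin{proof}
Write $r=|(z,w)|$. The sections $r\,\partial_z$ and $re^{\frac{\pi i}2\log_2r}\partial_w$ are $g$-invariant. They trivialize $T\F$ and $TM/T\F$, so Theorem~\ref{thm:mainFol} applies.

A nowhere vanishing section of $TM/T\F$ lifts to a function $\sigma\colon\C^2\setminus\{0\}\to\C\setminus\{0\}$ with $\sigma\circ g=2i\sigma$. Its argument $\theta$ is a well-defined real function, and $\theta\circ g=\theta+c$ for a constant $c\in\frac\pi2+2\pi\Z$. In particular $c\neq0$. The function $\theta-c\log_2r$ is $g$-invariant and therefore bounded. So on the leaf $\C\times\{1\}$ the function $\theta/c$ tends to $+\infty$ at infinity and has a minimum. At this point $\sigma\wedge\nabla\sigma$ vanishes.
\end{proof}

Finally, the assumption of constant growth in Corollary~\ref{cor:growth} cannot be dropped.

\begin{ex}\label{ex:generic}
On $\R^4$ consider $X=\partial_s$ and $Y=\partial_t+s\,\partial_x+(s^3/3+st^2)\,\partial_y$. Then $L=[X,Y]=\partial_x+(s^2+t^2)\,\partial_y$, and
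$$\big(\det(X,Y,L,[X,L]),\ \det(X,Y,L,[Y,L])\big)=(2s,2t).$$
This map has degree one on every circle around the origin of the $(s,t)$-plane. So the corresponding map of any $C^2$-close plane field has a zero, and at that point the Engel condition fails. A neighborhood of the origin of this model can be inserted into any plane field by a $C^0$-small homotopy. Hence every homotopy class of plane fields contains a non-empty $C^2$-open set without Engel structures.
\end{ex}

\end{document}
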